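# Nonlinear Landau damping and the survival threshold for the relativistic Vlasov–Poisson system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the nonlinear asymptotic stability of homogeneous equilibria with a nontrivial survival threshold for a collisionless plasma with unscreened Coulomb interaction. The model is the relativistic Vlasov–Poisson system on $\mathbb R^3$. The equilibria are radial, with an arbitrary smooth positive core and a tail $|v|^{-M}$, $4<M<17/4$. The perturbations are small, localized, neutral and $C^1$, with no symmetry. Above the threshold the electric field decays like $t^{-3}$. Below it the field scatters to undamped Langmuir waves, which carry energy to infinity and disperse at the sharp rate $t^{-3/2}$. The particles scatter to free transport. The main new analysis concerns the threshold itself, where the surviving waves resonate with the fastest particles.

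## 1. Introduction

Does the electric field of a disturbed plasma give its energy back to the particles? Linear theory says that short waves do, while long waves may oscillate forever. In this paper we prove both statements for the nonlinear relativistic Vlasov–Poisson system
$$
\partial_tF+\hat v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=-\nabla_x\phi,\qquad -\Delta_x\phi=\int F\,dv-n_{\rm ions}\tag{1.1}
$$
on $\mathbb R^3_x\times\mathbb R^3_v$, where $\hat v=v/\langle v\rangle$. We write $F=\mu+f$, with $\mu(v)=\varphi(\langle v\rangle)$ and $\int\mu\,dv=n_{\rm ions}$.

### 1.1. Phase mixing and Landau damping

Under a uniform Penrose condition, the field decays by phase mixing. The nonlinear theory is due to Mouhot and Villani [12] on the torus, with a relativistic version by Young [18], and to [1, 5] for screened interactions on $\mathbb R^3$.

For the Coulomb interaction in the whole space, that condition fails at low frequency [4]. Nonlinear stability has been proved for the nonrelativistic Poisson equilibrium, in dimension three [8, 13] and two [7]. Near that equilibrium every Fourier mode is still damped, at the rate $e^{-|k|t}$.

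### 1.2. Survival threshold

When particle speeds are bounded, a wave that is faster than all particles is not damped at all [17, 14, 6]. For any unit vector $e$, the image of the measure $-\varphi'(\langle v\rangle)dv$ under $v\mapsto e\cdot\hat v$ has the density
$$
m(u)=-2\pi\int_{\gamma_u}^\infty\varphi'(s)s^2ds=2\pi\gamma_u^2\varphi(\gamma_u)+4\pi\int_{\gamma_u}^\infty\varphi(s)s\,ds,\qquad \gamma_u=(1-u^2)^{-1/2}.
$$
The survival threshold $\kappa_0>0$ and the Langmuir frequency $\omega(r)\ge r$, for $0\le r\le\kappa_0$, are defined by
$$
\kappa_0^2=\int_{-1}^1\frac{u^2m(u)}{1-u^2}du,\qquad \int_{-1}^1\frac{u^2m(u)}{\omega(r)^2-u^2r^2}du=1.\tag{1.2}
$$
In the linearized problem, modes with $|k|<\kappa_0$ oscillate like $e^{\mp it\omega(|k|)}$, and modes with $|k|>\kappa_0$ decay. Li, Q.-H. Nguyen and Xue [11] recently obtained pointwise linear estimates across the threshold, including for relativistic power-law equilibria.

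T. T. Nguyen [15] raised the nonlinear validity of this picture as an open problem. He treated the Vlasov–Klein–Gordon system, which models the region below the threshold. In that model the waves are faster than the particles at every wave number, so the threshold is never reached.

### 1.3. Main results

We assume that $\varphi\in C^\infty([1,\infty))$ and
$$
\varphi(s)\gtrsim s^{-M},\qquad |\varphi^{(n)}(s)|\lesssim_n s^{-M-n}\quad(n\ge0),\qquad 4<M<\tfrac{17}4.\tag{1.3}
$$
Neither monotonicity nor smallness is required. An example is the relativistic Maxwellian plus any positive multiple of $\langle v\rangle^{-M}$. The range contains the exponent $4.22$–$4.23$ predicted for acceleration at ultrarelativistic shocks [9, 10].

**Theorem 1.1.** *Assume (1.3) and fix $\delta>0$. Let $f_0\in C^1$ satisfy*
$$
|f_0|+|\nabla_{x,v}f_0|\le\epsilon_0\langle x\rangle^{-8}\langle v\rangle^{-8},\qquad \iint f_0\,dxdv=0.
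$$
*If $\epsilon_0$ is small enough, (1.1) has a unique global classical solution with $F(0)=\mu+f_0$, and the following hold.*

*(i) Decay. We have $E=E^{osc}+E^r$, with*
$$
|E^{osc}|+|\nabla E^{osc}|\lesssim\epsilon_0\langle t,x\rangle^{-3/2},\qquad |E^r|\lesssim\epsilon_0\langle t,x\rangle^{-3+\delta},\qquad|\nabla E^r|\lesssim\epsilon_0\langle t,x\rangle^{-3}.
$$

*(ii) Phase mixing above the threshold. If $P(|k|)$ is smooth, vanishes near $[0,\kappa_0]$ and equals $1$ near infinity, then $|P(|D|)E|\lesssim_P\epsilon_0\langle t,x\rangle^{-3}$.*

*(iii) Survival below the threshold. There are $E_\pm\in L^2$, with Fourier support in $\{|k|\le\kappa_0\}$, such that*
$$
\Big\|E(t)-\sum_\pm e^{\mp it\omega(|D|)}E_\pm\Big\|_{L^2}\to0\quad\text{as }t\to\infty,\qquad \|E_\pm-E_\pm^{lin}\|_{L^2}\lesssim\epsilon_0^2.
$$
*Here $E^{lin}_\pm$ are the amplitudes of the linearized solution. For $0<|k|<\kappa_0$, $\widehat E^{lin}_\pm(k)$ is a nonvanishing multiple of $k\int\widehat f_0(k,v)(\pm\omega(|k|)-k\cdot\hat v)^{-1}dv$.*

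Uniqueness is meant among $C^1$ solutions for which $\|E\|_{L^2\cap L^\infty}$ and $\|\langle v\rangle^2f\|_{L^2}$ are locally bounded in time.

**Corollary 1.2.** *As $t\to\infty$, $f(t,x+t\hat v,v)$ converges uniformly, and $\|E(t)\|_{L^2}^2\to\sum_\pm\|E_\pm\|_{L^2}^2$. For all sufficiently small nonzero multiples of a datum with $E_\pm^{lin}\ne0$, this limit is positive and $\liminf t^{3/2}\|E(t)\|_{L^\infty}>0$.*

To our knowledge, this is the first nonlinear asymptotic stability theorem for a Coulomb plasma in the whole space in which undamped Langmuir waves are present. For spherically symmetric data the solutions also solve the relativistic Vlasov–Maxwell system, with zero magnetic field.

Compactly supported equilibria and faster tails are not covered. The bound $M>4$ makes the dispersion function $C^1$ at the threshold. The bound $M<17/4$ is a limitation of our method.

### 1.4. Difficulties and main ideas

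We follow [5, 15] in working along characteristics, and [15] in splitting the field into an oscillatory part and a regular part of size $t^{-3}$.

**Particles in an oscillatory field.** In [15] the waves are integrated along trajectories by dividing by $\omega-k\cdot\hat v$. Here this divisor degenerates at the threshold. We decompose it in boxes on the light cone and remove only the nonresonant boxes. The removal is an exact canonical change of variables, the oscillation-centre transformation of plasma physics [2, 3].

**Resonant particles.** The resonant field decays too slowly to be included in the regular part. Two gains compensate for this. A particle of energy $\gamma$ has inertia at least $\gamma$, and it resonates mainly with waves in a narrow tube around its own direction. We propagate this directional localization nonlinearly.

**Decay of the waves.** The current has size $t^{-3}$, whereas the wave estimate needs $t^{-4-}$. Products of two Langmuir waves have no spacetime spectrum near the Langmuir branch. This is the nonresonance behind Shatah's normal forms [16]. The remaining nonresonant terms are integrable in spacetime.

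**Loss of derivatives.** The rate $t^{-3}$ is critical, so no logarithm can be lost in the force. We close in a Hölder space, and need no hierarchy of higher norms.

### 1.5. Outline of the paper

- Section 2 contains the linear theory.
- Section 3 sets up the iteration and proves Theorem 1.1 from two propositions.
- Section 4 studies the characteristics.
- Sections 5 and 6 prove the two propositions.

Functions are defined for all $t\in\mathbb R$, and $\Lambda=\langle t,x\rangle$. Multipliers $a(D)$ act on $e^{i(k\cdot x-\tau t)}$ by $a(\tau,k)$, and *spectrum* means spacetime Fourier support. The parameters $\sigma,d,p,\lambda$ are dyadic. We set
$$
\beta=\tfrac M2-1\in(1,\tfrac98),\qquad c=\tfrac{\beta-1}6,\qquad \varkappa=4(\beta-1)+4\nu,\qquad g=1-2\varkappa,
$$
where $0<\nu\le(\beta-1)/24$ is so small that $\varkappa<1/2$. Thus $g>0$. Finally, $0<\alpha<\frac1{10}\min(\nu,g,c,\delta)$.

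## 2. Linear theory

### 2.1. Resolvent equation

Let $L=\partial_t+\hat v\cdot\nabla_x$. The linear response to a potential $h(t,x,v)$ is
$$
\mathcal F[h]=\nabla_v\mu\cdot\int_0^\infty\nabla_xh(t-s,x-s\hat v,v)\,ds.
$$
The operator $\phi\mapsto\int\mathcal F[\phi]dv$ has the symbol $H(\tau/|k|)$, where
$$
H(z)=\int_{-1}^1\frac{u\,m(u)}{z-u}du=\int_{-1}^1\frac{u^2m(u)}{z^2-u^2}du,\qquad\Im z>0.
$$
Put $G=(|k|^2-H(\tau/|k|))^{-1}$. For real $\tau$ we take boundary values from $\Im\tau>0$.

By neutrality, $\rho_0=\int f_0\,dv$ equals $\operatorname{div}\Pi_0$, where
$$
\Pi_0=-\int_0^1s^{-4}x\rho_0(x/s)\,ds=O(\epsilon_0|x|^{-2}\langle x\rangle^{-5}).
$$
Consider sources $S,J=O(\Lambda^{-3+\alpha})$ that vanish for $t<0$ and satisfy
$$
\partial_tS+\operatorname{div}J'=0,\qquad J':=J-\delta_{t=0}\Pi_0.\tag{2.1}
$$
The solution of $-\Delta\phi-\int\mathcal F[\phi]dv=S$ that vanishes for $t<0$ is
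$$
\widehat\phi=G\widehat S=G\,\tau^{-1}k\cdot\widehat{J'}.\tag{2.2}
$$
The function $\tau/(|k|^2G)=\tau-\int u^2m(u)(\tau-|k|u)^{-1}du$ has imaginary part at least $\Im\tau$. Its reciprocal is therefore the Cauchy transform of a probability measure $\mathsf p_k$, and
$$
\widehat E(t,k)=-\int_{[0,t]}\Big(\int e^{-is(t-t')}d\mathsf p_k(s)\Big)\frac{k\otimes k}{|k|^2}\widehat{J'}(t',k)\,dt'.\tag{2.3}
$$
In particular, $E\in C_b([0,\infty);L^2)$ depends continuously on $J\in L^1_tL^2_x$.

### 2.2. Langmuir waves

**Lemma 2.1.**

*(a) $H$ is $C^1$ on $\{\Im z\ge0\}$. On $\mathbb R$ it has no zeros and is smooth away from $\pm1$. Near $\pm1$, $|H^{(n)}(z)|\lesssim||z|-1|^{\beta-n}$ for $n\ge2$.*

*(b) For $k\neq0$, the real zeros of $G^{-1}$ are the points of $\Sigma=\{|\tau|=\omega(|k|),\ |k|\le\kappa_0\}$. The function $\omega(|k|)$ is smooth on $|k|<\kappa_0$, $\omega''(r)\gtrsim(\kappa_0-r)^{\beta-2}$, and $c_0:=\omega'(\kappa_0)\in(0,1)$.*

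*(c) $(\Sigma+\Sigma)\cap\Sigma=\emptyset$.*

*Proof.* By (1.3), $m\approx(1-u^2)^\beta$ and $|m^{(n)}|\lesssim(1-u^2)^{\beta-n}$. Its extension by zero is $C^{1,\beta-1}$, so $H$ is $C^1$. The dyadic piece of $m$ at distance $d$ from $1$ contributes $O(d^{\beta+1}(d+|z-1|)^{-n-1})$ to $H^{(n)}$, which gives the derivative bounds. On the real axis, $\Im H=-\pi zm(z)$, $H(0)<0$, and $H$ decreases from $\kappa_0^2$ to $0$ on $[1,\infty)$, with $H'(1)<0$. This proves (a), identifies $\Sigma$, and shows that $\omega(r)/r$ strictly decreases.

The graph of $\omega$ is the level set $\Psi=1$ of
$$
\Psi(\omega,r)=\int\frac{u^2m(u)\,du}{(\omega-ur)(\omega+ur)},
$$
a smooth function of $(\omega,r^2)$ on $\omega>r$. Since $\beta>1$, we have $-\partial_\omega\Psi\approx1$ on the graph. Also $\omega'$ equals $r/\omega$ times an average of $u^2$, so $0<c_0<1$. The Hessian of $1/(ab)$ in the direction $(a',b')$ is at least $a'^2/(a^3b)$. Hence
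$$
\omega''\gtrsim\int u^2m(u)(\omega'-u)^2(\omega-ur)^{-3}du\gtrsim(\kappa_0-r)^{\beta-2}.
$$
Finally, $\omega$ increases and $\omega/r$ strictly decreases. Thus $\omega(|k+l|)<\omega(|k|)+\omega(|l|)$, which gives (c). ∎

### 2.3. Green function near the threshold

We describe symbols for $\tau>0$. The other half-space follows from $(\tau,k)\mapsto-(\tau,k)$. Put
$$
r=|k|,\qquad\hat k=k/r,\qquad\zeta=\tau/r-1.
$$
Fix a small $\sigma_0$. Then fix a sufficiently small compact symmetric neighbourhood $\mathcal N$ of $\Sigma$, so that in particular $\zeta\ge-\sigma_0/100$ on $\mathcal N$ and
$$
(\mathcal N+\mathcal N)\cap\mathcal N=\emptyset.\tag{2.4}
$$
Let $\psi,\tilde\psi$ be cutoffs supported in $\mathcal N$, even in $\tau$ and radial in $k$, with $\psi=1$ near $\Sigma$ and $\tilde\psi=1$ on $\operatorname{supp}\psi$.

Let $N=20$ and let $N_0$ be a sufficiently large integer. We use the following classes of symbols, all supported in $\mathcal N$.

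- An *outer symbol* has $C^{N_0}$ norm at most $1$.
- For $\sigma\le\sigma_0$ and $|e|=1$, a *$(\sigma,e)$-box* is supported in $\{|\zeta|\le\sigma,\ |\hat k-e|\le\sqrt\sigma\}$. Its derivatives of order at most $N_0$ in $\sigma\partial_\zeta$, $\partial_r$, $\sqrt\sigma\nabla_{\hat k}$ are bounded by $1$.
- A box is *resonant* if $\zeta\le-\sigma/40$ on its support.

Fixed constant multiples will not be distinguished. Define
$$
\mathfrak d_{\sigma,e}=\Big(1+\frac{\sqrt\sigma\,|x\times e|}{1+\sigma\Lambda}\Big)^{-2},\qquad 
\mathcal E^n_{\sigma,e}=\frac{\sigma^{2-\nu}\,\mathfrak d_{\sigma,e}}{(1+\sigma\Lambda)(1+\sigma^\beta\Lambda)^{n}}.
$$
Note that $\mathfrak d_{\sigma,e}\gtrsim\sigma$ and $\mathcal E^{1/2}_{1,e}\approx\Lambda^{-3/2}$. Moreover,
$$
\mathcal E^{1/2}_{\sigma',e'}\lesssim\mathcal E^{1/2}_{\sigma,e}\qquad\text{if }\sigma'\le\sigma\le1\text{ and }|e-e'|\lesssim\sqrt\sigma.\tag{2.5}
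$$
Indeed, the amplitude $\mathcal E^{1/2}/\mathfrak d$ increases with $\sigma$, and so does its product with the squared width $\sigma^{-1}(1+\sigma\Lambda)^2$.

**Proposition 2.2.** *If $a$ is a $(\sigma,e)$-box, the kernel $\mathcal K[a]$ of $aG$ satisfies*
$$
|\mathcal K[a]|\lesssim\log(2/\sigma)\,\sigma^2(1+\sigma\Lambda)^{-1}(1+\sigma^\beta\Lambda)^{-n}\,\mathfrak d_{\sigma,e}^N\tag{2.6}
$$
*with $n=1/2$, and with $n=N$ if $a$ is resonant. If $a$ is a box or an outer symbol, the kernel of $aG\,k\otimes k/\tau$ is $O(\Lambda^{-3/2})$.*

The unlocalized $t^{-3/2}$ bound for power-law profiles is proved in [11], also by means of bounded-variation amplitudes and a complex deformation. We need the dependence on the box.

*Proof.* For fixed $\hat k$, consider
$$
I(t,\rho)=\iint a\,G\,e^{i(r\rho-\tau t)}d\tau dr,\qquad R=\langle t,\rho\rangle,
$$
with the factor $r^2$ absorbed in $a$. Up to a constant, $\mathcal K[a]=\int_{S^2}I(t,\hat k\cdot x)\,d\hat k$.

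*Step 1: the interior.* We claim that
$$
|I|\lesssim\sigma\log(2/\sigma)(1+\sigma|t|)^{-N-1}\qquad\text{if }|\rho|\le c_0|t|/4.\tag{2.7}
$$
Let $\mathsf D=G^{-1}$. At real points near the threshold, $\Im\mathsf D\ge0$. At the threshold, $\nabla_{\tau,r}\mathsf D$ is a positive multiple of $(1,-c_0)$. Take $Y=(1,0)$ if $t\le0$, and $Y=(-1,-2/c_0)$ if $t>0$. Both vectors lie in the convex cone $\{Y_\tau>Y_r,\ Y_\tau>c_0Y_r\}$. The shift by $isY$ therefore keeps $\tau/r$ in the upper half-plane, and
$$
|\mathsf D(\cdot+isY)|\gtrsim|\mathsf D|+s\qquad(0<s\le\sigma).
$$
Since $|\mathsf D|\ge|r^2-\Re H(1+\zeta)|$, the integral of $|G(\cdot+isY)|$ over the box is $O(\sigma\log(2/s))$. The shifted exponential is at most $e^{-s|t|/2}$.

Let $\Phi=Ge^{i(r\rho-\tau t)}$ and $a_s=\sum_{j\le2N}(is\partial_Y)^ja/j!$. By holomorphy,
$$
\frac d{ds}\iint a_s\,\Phi(\cdot+isY)=-\frac{s^{2N}}{(2N)!}\iint\big((i\partial_Y)^{2N+1}a\big)\,\Phi(\cdot+isY).
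$$
Integration over $0<s<\sigma$ gives (2.7). For any fixed $(t,\rho)$, the same identity shows that the region $|\zeta|\le d$ contributes $o(1)$ as $d\to0$. We may thus treat $\zeta<0$ and $\zeta>0$ separately.

*Step 2: all $(t,\rho)$.* We claim that
$$
|I|\lesssim\sigma\log(2/\sigma)(1+\sigma^\beta R)^{-n}.\tag{2.8}
$$
On a layer $\zeta\approx-d$ we have $\Im\mathsf D\approx d^\beta$. Hence $|\partial^jG|\lesssim d^{-\beta j}|G|$ and $\iint|G|\lesssim d\log(2/d)$. By integration by parts, the layer contributes $O(d\log(2/d)(1+d^\beta R)^{-N})$. This settles resonant boxes. Summation over $d\lesssim\sigma$ settles the part $\zeta<0$ of any box.

For $\zeta>0$ put $\kappa=\sqrt{H(1+\zeta)}$. Then $G=(r+\kappa)^{-1}(r-\kappa+i0)^{-1}$. The $r$-integral at fixed $\zeta$ equals
$$
e^{i(\kappa\rho-\omega(\kappa)t)}\,\Theta(\zeta,\rho-(1+\zeta)t),\qquad|\Theta|+\sigma|\partial_\zeta\Theta|+\langle y\rangle^2|\partial_y\Theta|\lesssim1,
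$$
where $\Theta=\Theta(\zeta,y)$. In the variable $\kappa$, the amplitude, including $d\zeta/d\kappa$, has bounded variation. If $|\rho|\le2|t|$, van der Corput's lemma and $\omega''\gtrsim\sigma^{\beta-2}$ give (2.8). Otherwise the derivative of the phase is monotone and of size $|\rho|$, which gives $\min(\sigma,|\rho|^{-1})$.

*Step 3: the angular integral.* The cap has area $O(\sigma)$, so (2.7) suffices when $|x|\le c_0|t|/4$. We may therefore assume $|x|\approx\Lambda$.

If $|x\times e|\ge|x|/2$, integration by parts in $\hat k$ gains any power of $(1+\sqrt\sigma\Lambda)^{-1}$. Otherwise $|\hat k\cdot x|\approx\Lambda$. In polar coordinates $(\vartheta,\vartheta')$ about $x$, we have $\iint|\partial_\vartheta a|\,d\vartheta d\vartheta'\lesssim1$. One integration by parts in $\vartheta$ therefore replaces the area $\sigma$ by $|x|^{-1}$. With (2.8), this proves (2.6) without the factor $\mathfrak d^N$.

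For that factor, take $e=e_3$, $j\in\{1,2\}$ and $\Omega=k_3\partial_{k_j}-k_j\partial_{k_3}$. Since $\Omega G=0$,
$$
x_j\mathcal K[a]=i\mathcal K[\Omega(a/k_3)]+x_3\mathcal K[ak_j/k_3].
$$
The new symbols are $\sigma^{-1/2}$ and $\sigma^{1/2}$ times boxes of the same kind. Iteration gives (2.6).

*Step 4: outer symbols.* After removing finitely many boxes of scale $\sigma_0$, we are away from the threshold. There $|k|^2G$ is a smooth multiple of $(\tau-\omega(|k|)+i0)^{-1}$. It remains to bound $\int e^{i(k\cdot x-\omega t)}\hat k\otimes\hat k\,dk$ with a smooth cutoff in $|k|<\kappa_0$.

The Hessian of $\omega(|k|)$ is nondegenerate. Hence the dyadic piece $|k|\approx\lambda$ is $O(\Lambda^{-3/2})$ if $|x|\approx\lambda|t|$, and is $O(\lambda^3(1+\lambda|x|+\lambda^2|t|)^{-N})$ otherwise. These bounds sum to $O(\Lambda^{-3/2})$. ∎

### 2.4. The regular part

For a function of $(t,x)$, let $|u|_j$ and $|u|_{j+\alpha}$ denote its spatial $C^j$ and $C^{j,\alpha}$ norms on a ball of fixed small radius about $x$. Define
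$$
\|S\|_{\mathcal Y}=\sup\Lambda^{3-\alpha}|S|+\sup_{|\eta|\le\Lambda/100}\Lambda^3|\eta|^{-\alpha}|S(t,x+\eta)-S(t,x)|.
$$

**Proposition 2.3.** *Let $\phi$ be given by (2.2), and let $\epsilon_1=\epsilon_0+\|S\|_{\mathcal Y}+\|J\|_{\mathcal Y}$. Then $(1-\psi(D))\phi=\phi^r+\partial_t\theta$, where, with $A=\nabla\theta$,*
$$
|\phi^r|+|A|+|\partial_tA|\lesssim\epsilon_1\Lambda^{-3+2\alpha},\qquad|\nabla\phi^r|_{1+\alpha}+|\nabla A|_5+|\nabla\partial_tA|_1\lesssim\epsilon_1\Lambda^{-3}.\tag{2.9}
$$
*Also $|P(|D|)\nabla\phi|\lesssim\epsilon_1\Lambda^{-3}$ for $P$ as in Theorem 1.1.*

*Proof.* Let $\Xi$ be a product of cutoffs in $|k|$ and $|k|/|\tau|$, supported in $\{|k|\le1,\ |\tau|\ge2|k|\}$ and equal to $1$ on $\{|k|\le\frac12,\ |\tau|\ge4|k|\}$. With $z=\tau/|k|$, set
$$
\widehat{\phi^r}=(1-\Xi)(1-\psi)G\widehat S,\qquad\widehat A=-\frac{\Xi(1-\psi)}{\tau^2-z^2H(z)}\,\hat k\otimes\hat k\,\widehat{J'}.
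$$
Let $P_\lambda$ localize to $|k|\approx\lambda$. On this annulus,
$$
1=\sum_{j=1}^3(e^{ik\cdot\eta_j}-1)\,c_j(k/\lambda),\qquad|\eta_j|\approx\lambda^{-1},\tag{2.10}
$$
with $c_j$ smooth. We may thus replace $S$ and $J$ by their increments. These are bounded by $\epsilon_1\lambda^{-\alpha}$ times the sum of $\Lambda^{-3}$ and its translate by $\eta_j$.

By Lemma 2.1, the symbol defining $P_\lambda\phi^r$ is $O(\langle\lambda\rangle^{-2})$. Multiply it by $\langle\lambda\rangle^2$ and rescale to $|k|\approx1$. Subtracting its first-order Taylor polynomials at $z=\pm1$, we write it as the sum of three parts:

- a function of $k$ alone, present only when $\lambda\gtrsim1$;
- a smooth symbol that is $O(\langle\tau\rangle^{-2})$ with all derivatives;
- a sum $\sum_dd^\beta b_d$, with $b_d$ radial and adapted to $||z|-1|\approx d$.

By radial Fourier inversion, the kernel of $b_d$ is $O(d\Lambda^{-1}\langle d\Lambda\rangle^{-N}\langle|t|-|x|\rangle^{-N})$. Apart from a spatial mollifier, the full kernel is therefore bounded by
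$$
\lambda^4\langle\lambda t,\lambda x\rangle^{-2-\beta}\langle\lambda(|t|-|x|)\rangle^{-N}.
$$
This is integrable because $\beta>1$, and its convolution with $\Lambda^{-3}$ is $O((\Lambda+\lambda^{-1})^{-3})$. Indeed, when $\lambda\Lambda\ge1$, a source shell of radius $R\le\Lambda/2$ contributes $\lambda^4(\lambda\Lambda)^{-2-\beta}\min(R,\lambda^{-1})$. These terms sum to $O(\Lambda^{-3}(\lambda\Lambda)^{1-\beta}\log(2\lambda\Lambda))$. The other regions are immediate. Thus
$$
|P_\lambda\phi^r|\lesssim\epsilon_1\langle\lambda\rangle^{-2}\lambda^{-\alpha}(\Lambda+\lambda^{-1})^{-3}.
$$
Summation in $\lambda$ gives the bounds on $\phi^r$. The same argument applies to $PG$.

The denominator in $\widehat A$ has size $\langle\tau\rangle^2$. The piece $|k|\approx\lambda\lesssim1$, $|\tau|\approx\lambda'\gtrsim\lambda$ has a kernel of size $\langle\lambda'\rangle^{-2}\lambda'\lambda^3\langle\lambda't\rangle^{-N}\langle\lambda x\rangle^{-N}$. Convolving and summing in $\lambda'$, we get
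$$
|P_\lambda A|+|P_\lambda\partial_tA|\lesssim\epsilon_1\lambda^{-\alpha}\log^2(2+\lambda^{-1})(\Lambda+\lambda^{-1})^{-3}.
$$
For the contribution of $\delta_{t=0}\Pi_0$ to $\partial_tA$, we use that the leading term $\tau^{-1}$ of the symbol at infinity is odd, so its time kernel is bounded. Summation in $\lambda$ completes the proof. ∎

## 3. Nonlinear iterative scheme

### 3.1. Bootstrap assumptions

Let $\epsilon_0\le\epsilon\ll1$ and $\bar\epsilon=\epsilon_0+\epsilon^2$. All potentials are normalized to vanish as $|x|\to\infty$. Let $\mathcal B$ be the set of real $\phi\in L^\infty(\mathbb R^4)$ that vanish for $t<0$ and satisfy the following, with $\phi^{osc}=\psi(D)\phi$.

- **(B1)** $|\nabla\phi^{osc}|\le\epsilon\Lambda^{-3/2}$.
- **(B2)** For every $(\sigma,e)$-box $a$, $|a(D)\phi^{osc}|\le\epsilon\mathcal E^{1/2}_{\sigma,e}$. If $a$ is resonant, $|a(D)\phi^{osc}|\le\epsilon\mathcal E^2_{\sigma,e}$.
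- **(B3)** $\phi-\phi^{osc}=\phi^r+\partial_t\theta$, where (2.9) holds with "$\le\epsilon$" in place of "$\lesssim\epsilon_1$".

Given $\phi\in\mathcal B$, let $F$ solve the Vlasov equation with field $-\nabla\phi$ and datum $\mu+f_0$. Set $F=\mu$ for $t<0$. The sources
$$
(S,J)=\int(1,\hat v)\big(F-\mu-\mathcal F[\phi]\big)dv
$$
satisfy (2.1). Let $\mathcal T\phi$ be the corresponding potential (2.2). A fixed point of $\mathcal T$ solves (1.1).

**Proposition 3.1.** *We have $\|S\|_{\mathcal Y}+\|J\|_{\mathcal Y}\lesssim\bar\epsilon$. Moreover, $J$ differs from the current of the freely transported datum $f_0$ by $O(\epsilon^2\Lambda^{-3+\alpha})$.*

**Proposition 3.2.** *The potential $\mathcal T\phi$ satisfies (B1) and (B2) with $C\bar\epsilon$ in place of $\epsilon$.*

### 3.2. Proof of Theorem 1.1

Take $\epsilon=C_1\epsilon_0$ with $C_1$ large. By Propositions 2.3, 3.1 and 3.2, $\mathcal T$ maps $\mathcal B$ into itself when $\epsilon_0$ is small. The set $\mathcal B$ is convex, and it is compact and metrizable in the weak-$*$ topology of $L^\infty$.

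Suppose $\phi_n\to\phi$ in $\mathcal B$. The fields are uniformly Lipschitz in $x$, so the characteristics converge, and $J_n\to J$ pointwise. Proposition 3.1 and dominated convergence give convergence in $L^1_tL^2_x$. By (2.3), $\mathcal T$ is continuous. The Schauder–Tychonoff theorem gives a fixed point. Its field is continuous in $t\ge0$ and uniformly $C^{1,\alpha}$ in $x$, so $F$ is $C^1$.

For uniqueness, note that $|\nabla_vF|\le C(t)\langle v\rangle^{-M-1}$. If $(F_1,E_1)$ is another solution, then $F_1-F$ is transported by the flow of $E_1$ with source $-(E_1-E)\cdot\nabla_vF$. Also $\|\partial_t(E_1-E)\|_{L^2}\lesssim\|\langle v\rangle^2(F_1-F)\|_{L^2}$. Gronwall's lemma applies.

Parts (i) and (ii) follow from (B1) and Proposition 2.3, with $E^{osc}=-\nabla\phi^{osc}$ and $E^r=-\nabla\phi^r-\partial_tA$.

For (iii) we use (2.3). By Lemma 2.1, for $|k|\ne0,\kappa_0$, the measure $\mathsf p_k$ consists of an absolutely continuous part, an atom at $0$, and, if $|k|<\kappa_0$, atoms at $\pm\omega(|k|)$.

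- The absolutely continuous part contributes $o(1)$ in $L^2$, by the Riemann–Lebesgue lemma and dominated convergence.
- The atom at $0$ contributes $o(1)$, because $\operatorname{div}\int_{[0,t]}J'=-S(t)\to0$.
- The other two atoms give
$$
\widehat E_\pm=-\mathsf p_k(\{\pm\omega\})\,\hat k\otimes\hat k\,\widehat{J'}(\pm\omega,k)\,\mathbf 1_{|k|<\kappa_0}.
$$

The linearized solution corresponds to the free transport sources, for which $k\cdot\widehat{J'}=i\tau\int\widehat f_0(\tau-k\cdot\hat v)^{-1}dv$. The last statement of Proposition 3.1 completes the proof. ∎

## 4. Characteristics

From now on $\phi\in\mathcal B$ is fixed.

### 4.1. Phase space weights

For a momentum $w$, let $\gamma=\langle w\rangle$ and $B=(I-\hat w\otimes\hat w)^{1/2}$. The eigenvalues of $B$ are $1,1,\gamma^{-1}$, and $\nabla_w\hat w=B^2/\gamma$. Put
$$
|\xi|_*=|B\xi|,\qquad|y|^*=|B^{-1}y|,\qquad\nabla_*=B\nabla_x,\qquad\nabla^*=B^{-1}\nabla_w.
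$$
Along $|\cdot|_*$-unit vectors, the derivatives of $\log\gamma$ are $O(1)$, and those of $\gamma$ of order at least two are $O(1/\gamma)$. This follows by induction from $\nabla^2\gamma=B^2/\gamma$. Consequently $\gamma$ and these norms change by bounded factors on small balls of the metric $|dx|+|dw|_*$. For functions of $(t,x,w)$, the local norms $|\cdot|_j$ and $|\cdot|_{j+\alpha}$ refer to this metric, with $B$ frozen at the centre.

We use the weights
$$
\bar\gamma=\min(\gamma,\Lambda^{1/2}),\qquad\varpi=\min\Big(\bar\gamma,\frac\Lambda{|x\times\hat w|}\Big),
$$
$$
W=\Lambda^{-3}\bar\gamma^\varkappa\varpi^{1-\nu}\le\Lambda^{-9/4},\qquad X=\min(\Lambda^{-1+\nu},\gamma^{\beta-1}\Lambda^{-1-2c}).
$$
They change by bounded factors when $w$ moves in a small ball and $x$ moves by a small multiple of $1+\Lambda/\gamma$.

Let $\mathbf b=x-t\hat w$ and $b=\langle\mathbf b\rangle\lesssim\Lambda$. Let $\varpi_b\le b^{1/2}$ be the value of $\varpi$ at $(0,\mathbf b,w)$. Along the line $(s,\mathbf b+s\hat w,w)$ we have $\Lambda_s\approx b+|s|$ and $\varpi_s\lesssim\varpi_b\Lambda_s/b$. Therefore
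$$
K:=\int_{\mathbb R}(\Lambda_s/b)^{1+\nu/2}W_s\,ds\lesssim\min\big(b^{-5/4},\ \gamma^\varkappa b^{-2}\varpi_b^{1-\nu}\big).\tag{4.1}
$$

### 4.2. Integrated electric fields

Let $\varsigma=1-\hat k\cdot\hat w\gtrsim\gamma^{-2}$, so that $\tau-k\cdot\hat w=r(\zeta+\varsigma)$. Take a cutoff $\vartheta_0$ supported in $[-\frac12,\frac12]$ and equal to $1$ near $0$. Define
$$
\mathsf r_w=\tilde\psi\,\vartheta_0\Big(\frac{\zeta+\varsigma}\varsigma\Big),\qquad\mathsf n_w=\frac{i(\tilde\psi-\mathsf r_w)}{\tau-k\cdot\hat w}.
$$
With $L=\partial_t+\hat w\cdot\nabla_x$, we have
$$
L\,\mathsf n_w(D)+\mathsf r_w(D)=\tilde\psi(D).\tag{4.2}
$$

Decompose both symbols smoothly into the regions $\sigma/16\le(\zeta^2+\varsigma^2)^{1/2}\le\sigma/4$, where $\gamma^{-2}\lesssim\sigma\le\sigma_0$, and put $e=w/|w|$. On $\operatorname{supp}\mathsf r_w$ we have $\zeta\approx-\varsigma$. On $\operatorname{supp}\mathsf n_w$ we have $|\zeta+\varsigma|\gtrsim|\zeta|+\varsigma$. Hence:

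- $\mathsf r_w=\sum_\sigma\mathsf r_{\sigma,w}$ is a sum of resonant $(\sigma,e)$-boxes;
- $\mathsf n_w$ is an outer symbol plus a sum of $(\sigma,e)$-boxes with coefficients $\sigma^{-1}$.

Furthermore, $|\hat k|_*^2\le2\varsigma$ and $|(\nabla^*)^j\varsigma|\lesssim|\hat k|_*/\gamma$ for $j\ge1$. Thus, on the $\sigma$-piece, $\nabla_*$ gives a factor $\sqrt\sigma$. Any positive number of derivatives $\nabla^*$ gives a factor $(\gamma\sqrt\sigma)^{-1}\lesssim1$. On the outer piece, $\nabla^*$ gives a factor $k/\gamma$.

Set
$$
\chi^{osc}=\mathsf n_w(D)\phi^{osc},\qquad\phi^{res}=\mathsf r_w(D)\phi^{osc},\qquad\chi=\chi^{osc}+\theta,\qquad Z=\nabla_w\chi.
$$

**Lemma 4.1.** *We have*
$$
|\nabla_*\phi^{res}|_4\lesssim\epsilon W,\qquad|\phi^{res}|_4\lesssim\epsilon\bar\gamma W,\qquad|\nabla^*\phi^{res}|_4\lesssim\epsilon\bar\gamma^2W/\gamma,\tag{4.3}
$$
$$
|\nabla_x\chi|_4+|\nabla^*\chi|_4\lesssim\epsilon X,\qquad|\nabla_*\chi|_4\lesssim\epsilon\bar\gamma^{\beta-1+2\nu}\Lambda^{-3/2},\qquad|\nabla^*\chi|_4\lesssim\epsilon\Lambda^2W/\gamma.\tag{4.4}
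$$

*Proof.* The outer piece and $\theta$ are covered by (B1) and (B3). We sum (B2) over the boxes, writing $\rho=|x\times e|$.

For $\sigma\ge1/\Lambda$ we have $\sigma\gtrsim\bar\gamma^{-2}$ and $\mathfrak d\approx\min(1,\sigma\Lambda^2/\rho^2)$. Hence $\sum\sigma^{-(1-\nu)/2}\mathfrak d\lesssim\varpi^{1-\nu}$. Also
$$
\sigma^{1/2}\mathcal E^2\lesssim\Lambda^{-3}\bar\gamma^\varkappa\sigma^{-(1-\nu)/2}\mathfrak d,\qquad\sigma^{-3/2}\mathcal E^{1/2}\lesssim\Lambda^{-1}\bar\gamma^{3\nu}\sigma^{-(1-\nu)/2}\mathfrak d.
$$
This gives (4.3) and the last bound in (4.4) for these $\sigma$.

For $\sigma<1/\Lambda$ we have $\bar\gamma\approx\Lambda^{1/2}$ and $\mathcal E^n\approx\sigma^{2-\nu}(1+\sqrt\sigma\rho)^{-2}$. The sums for (4.3) are dominated by $\sigma\approx1/\Lambda$. Moreover, $\sum\sigma^{-3/2}\mathcal E^{1/2}\lesssim(\varpi/\Lambda)^{1-2\nu}\lesssim\Lambda^2W$.

The middle bound in (4.4) follows from $\mathcal E^{1/2}\le\min(\sigma^{2-\nu},\sigma^{1-\beta/2-\nu}\Lambda^{-3/2})$. Finally,
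$$
\sum\sigma^{-1}\mathcal E^{1/2}\lesssim\min(\Lambda^{-1+\nu},\gamma^{\beta+2\nu}\Lambda^{-3/2}).
$$
A geometric mean with weight $\frac34(\beta-1)$ on the second bound gives $X$. ∎

### 4.3. Oscillation centres

Define $(y,w)$ by
$$
v=w-\nabla_x\chi(t,x,w),\qquad y=x-\nabla_w\chi(t,x,w).
$$
The matrix $\nabla_x\nabla_w\chi$ is conjugate to $\nabla_*\nabla^*\chi=O(\epsilon)$, and the displacements are bounded. Thus $w\mapsto v$ and $x\mapsto y$ are global diffeomorphisms.

The transformation is canonical, with generating function $x\cdot w-\chi$. By (4.2), the new Hamiltonian $\langle v\rangle+\phi-\partial_t\chi$ equals $\gamma+\tilde h$, where $\tilde h(t,y,w)=h(t,x,w)$ and
$$
h=\phi^r-\hat w\cdot A+\phi^{res}+Q,\qquad Q=\langle w-\nabla_x\chi\rangle-\gamma+\hat w\cdot\nabla_x\chi.
$$
Let $h_0$ be $h$ with $Q$ replaced by $Q_2=|\nabla_*\chi^{osc}|^2/(2\gamma)$. In the next lemma all functions are evaluated at the same arguments, and $\nabla$ is the spatial gradient.

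**Lemma 4.2.** *Each of $h$, $h_0$, $\tilde h$ satisfies*
$$
|\nabla_*h|_{1+\alpha}\lesssim\epsilon W,\qquad|\nabla h|_{1+\alpha}\lesssim\epsilon\bar\gamma W,\qquad|\nabla^*h|_{1+\alpha}\lesssim\epsilon\Lambda W/\gamma,\qquad|h-\phi^{res}|_1\lesssim\epsilon\Lambda^{-3+2\alpha}.\tag{4.5}
$$
*Moreover, $|Q_2|_3\lesssim\epsilon^2\gamma^{-1/2}\Lambda^{-3}$, and*
$$
|\nabla(\tilde h-h_0)|_\alpha\lesssim\epsilon^2\Lambda^2W^2/\gamma,\qquad|\nabla(\tilde h-h_0-Z\cdot\nabla\phi^{res})|\lesssim\epsilon^2X\Lambda^{-3}.\tag{4.6}
$$

*Proof.* Taylor's formula in the norm $|\cdot|_*$ and (4.4) give
$$
|Q|_3+|Q_2|_3\lesssim\epsilon^2\gamma^{-1}\bar\gamma^\varkappa\Lambda^{-3},\qquad|Q-Q_2|_3\lesssim\epsilon^2\gamma^{-1}\bar\gamma^{2\varkappa}\Lambda^{-9/2+2\alpha}.
$$
With (B3) and (4.3), this proves (4.5) for $h$ and $h_0$. It also gives $|\nabla(h-\phi^{res})|_{1+\alpha}\lesssim\epsilon\Lambda^{-3}$, and likewise for $h_0$.

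Write $x=y+\tilde Z(t,y,w)$. By the implicit function theorem, $B^{-1}\tilde Z$ obeys the bounds of $\nabla^*\chi$, and $|B^{-1}(\tilde Z-Z)|_2\lesssim\epsilon^2X^2$. Now
$$
\tilde h-h=\int_0^1B^{-1}\tilde Z\cdot\nabla_*h(t,y+s\tilde Z,w)\,ds.
$$
Any first derivative of $\tilde h$ is that of $h$ at the shifted point, plus $\partial(B^{-1}\tilde Z)\cdot\nabla_*h$. These formulas give (4.5) for $\tilde h$ and the first bound in (4.6). For the second bound, expand $\phi^{res}$ one order further and use $XW\le\Lambda^{-3}$. ∎

### 4.4. Deflection of the particles

Set $\tilde f(t,y,w)=F(t,x,v)-\mu(w)$, and
$$
f^\flat=\tilde f-\mathcal F[h_0],\qquad\mathfrak f=\gamma^{-g}b^{-3}\varpi_b^{2-2\nu}.
$$

**Proposition 4.3.** *We have $|f^\flat|\lesssim\bar\epsilon\gamma^{-M-1}\mathfrak f$. The function $f^\flat-\mathbf 1_{t\ge0}f_0(\mathbf b,w)$ satisfies the same bound with $\epsilon^2$ in place of $\bar\epsilon$. If two points $(t,y,w)$ and $(t,y',w')$ are such that*
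$$
\mathfrak r:=|\mathbf b-\mathbf b'|+\gamma^2b^{\nu/2}\Lambda^{1-\nu/2}|\hat w-\hat w'|
$$
*is sufficiently small, then the values of $f^\flat$ at them differ by $O(\bar\epsilon\,\mathfrak r^\alpha\gamma^{-M-1}\mathfrak f)$.*

*Proof.* Let $(y_s,w_s)$, $s\le t$, be the trajectory of $\gamma+\tilde h$ through $(t,y,w)$. Write $y_s=\mathbf b+s\hat w+\xi_s$. Then
$$
w_s-w=\int_s^t\nabla_y\tilde h\,ds',\qquad\xi_s=-\int_s^t\big[(s'-s)(\nabla_w\hat w)\nabla_y\tilde h+\nabla_w\tilde h\big]ds',\tag{4.7}
$$
with the integrands evaluated on the trajectory.

Using only $W\le\Lambda^{-9/4}$ and continuity, we get $|w_s-w|_*\lesssim\epsilon$ and $|\xi_s|\lesssim\epsilon(1+s_-)/\gamma$, where $s_-=\max(-s,0)$. The weights on the trajectory are therefore comparable with those on the line.

Put $\lambda_s=b+s_-$. For $s\le s'$, the quantity $s'-s+\Lambda_{s'}$ is $O(\lambda_s\Lambda_{s'}/b)$, and it is $O(\lambda_s)$ if $s'\le0$. Hence (4.5) and (4.1) give
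$$
|w_s-w|_*\lesssim\epsilon K,\qquad|\xi_s|^*\lesssim\epsilon K\lambda_s/\gamma.\tag{4.8}
$$

Next we compare the two trajectories. Let $\mathsf m_s=(\Lambda_s/b)^{\nu/2}$ for $s>0$, and $\mathsf m_s=\Lambda_s/b$ for $s\le0$. At time $s\le t$, the two lines are at phase space distance $O(\mathfrak r\,\mathsf m_s)$. Let $U$ be the supremum over $s\le t$ of the distance between the trajectories divided by $\mathsf m_s$. It is finite by (4.8).

Subtract the two copies of (4.7) and estimate as before. The differences of $w_s-w$ and of $\xi_s$ obey (4.8) with an extra factor $U$. Since $\lambda_s\lesssim b\,\mathsf m_s$ and $bK\lesssim1$, we obtain $U\lesssim\mathfrak r+\epsilon U$. Thus $U\lesssim\mathfrak r$.

Particles are free for negative times, and $\nabla_x\chi\to0$ as $s\to-\infty$. Therefore
$$
\tilde f=\varphi(\gamma+\Gamma)-\varphi(\gamma)+\mathbf 1_{t\ge0}f_0(x_0,v_0),\qquad\Gamma=\int_{-\infty}^t\mathsf P(s,y_s,w_s)\,ds,\qquad\mathsf P=\hat w\cdot\nabla_y\tilde h.
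$$
Here $(x_0,v_0)$ are the original coordinates at time $0$. They lie within distance $O(\epsilon)$ of $(\mathbf b,w)$, and they differ by $O(\mathfrak r)$ between the two trajectories. So the term with $f_0$ satisfies all the claims.

Next, $|\Gamma|\lesssim\epsilon\int\bar\gamma W\lesssim\epsilon b^{1/2}K$. Replacing $\varphi(\gamma+\Gamma)-\varphi(\gamma)$ by $\varphi'(\gamma)\Gamma$ thus costs $O(\epsilon^2\gamma^{-M-2}bK^2)$.

We have $|\nabla_*\mathsf P|_\alpha\lesssim\epsilon W$ and $|\nabla^*\mathsf P|_\alpha\lesssim\epsilon\Lambda W/\gamma$. By the mean value formula and (4.8), replacing the trajectory by the line changes $\Gamma$ by $O(\epsilon^2bK^2/\gamma)$. By (4.6), replacing $\tilde h$ by $h_0$ changes it by $O(\epsilon^2\gamma^{-1}\int\Lambda^2W^2ds)$. What remains is $\mathcal F[h_0]$. All errors are $O(\epsilon^2\gamma^{-M-1}\mathfrak f)$, by (4.1) and $\Lambda_s^2W_s\lesssim\gamma^\varkappa b^{-1}\varpi_b^{1-\nu}$.

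In the difference of these errors at the two points, one factor gains either $\mathfrak r$ or $(\mathfrak r\Lambda_s/b)^\alpha$. Since $\alpha<\nu/2$, (4.1) still applies. ∎

Let $f^{res}=\mathcal F[\phi^{res}]$. Integrating Lemmas 4.1 and 4.2 along lines, and using $\varpi_b^2\le b$, we also obtain
$$
\begin{aligned}
|\tilde f-f^{res}|&\lesssim\epsilon\gamma^{-M-1}b^{-2},\\
|\tilde f|+|f^{res}|+|\mathcal F[h_0]|_{C^1_x}&\lesssim\epsilon\gamma^{-M-1}\bar\gamma^{1+\varkappa}b^{-2}\varpi_b,\\
|\nabla_*\mathcal F[h_0]|_{C^\alpha_x}&\lesssim\epsilon\gamma^{-M-1+\varkappa}b^{-2}\varpi_b,
\end{aligned}\tag{4.9}
$$
where the norms are local in $x$.

*Proof of Corollary 1.2.* Let $t'\ge t$, and follow the particle at $(t',\mathbf b+t'\hat v,v)$ back to time $t$. By (4.4), (4.7) and $W/\gamma\le\Lambda^{-11/4}$, its oscillation centre at time $t$ has parameters $(\mathbf b',w')$ with $|\mathbf b'-\mathbf b|\lesssim t^{-1/2}$ and $|\hat w'-\hat v|\lesssim t^{-3/2}$.

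On bounded sets of $(\mathbf b,v)$, Proposition 4.3 and (4.5) then give $f(t',\mathbf b+t'\hat v,v)-\tilde f(t,\mathbf b+t\hat v,v)\to0$ as $t\to\infty$, uniformly in $t'\ge t$. Outside a large bounded set, $f$ is uniformly small by (4.9) and (4.4). This is the uniform Cauchy criterion.

The limit of the energy follows from Theorem 1.1(iii), since the cross term tends to zero by the Riemann–Lebesgue lemma. Its positivity follows from $\|E_\pm-E_\pm^{lin}\|_{L^2}\lesssim\epsilon_0^2$. As $\omega'<1$, the limiting energy lies in $\{|x|\le t\}$. This gives the lower bound in $L^\infty$. ∎

## 5. Density decay estimates

### 5.1. Structure of the sources

Let $q(v)$ be $1$ or a component of $\hat v$, and put
$$
\mathcal J=q(w-\nabla_x\chi)\det(I-\nabla_x\nabla_w\chi),\qquad\mathcal J_1=-\operatorname{div}_w(q\nabla_x\chi).
$$
Then $\mathcal J_1$ is the linear part of $\mathcal J$, and $\int qF\,dv=\int(\mu+\tilde f(t,x-Z,w))\mathcal J\,dw$. Since $h_0-Q_2=\phi-L\chi$,
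$$
\int q\mathcal F[\phi]\,dw=\int\mu\mathcal J_1\,dw+\int q\mathcal F[h_0-Q_2]\,dw.
$$
The corresponding component of $(S,J)$ is therefore $T_1+T_2+T_3+T_4$, where
$$
\begin{aligned}
T_1&=\int\mu\,(\mathcal J-q-\mathcal J_1)\,dw,&T_3&=\int\big(\mathcal F[h_0](t,x-Z,w)\mathcal J-\mathcal F[h_0](t,x,w)\,q\big)dw,\\
T_2&=\int q\,\mathcal F[Q_2]\,dw,&T_4&=\int f^\flat(t,x-Z,w)\,\mathcal J\,dw.
\end{aligned}\tag{5.1}
$$

### 5.2. Velocity averages

Let $d\mathfrak n=\gamma^{-M-1}dw$. The shell $\gamma\approx p$ has measure $\approx p^{-2\beta}$. In the variable $u=\hat w$ we have $dw=\gamma^5du$, so $d\mathfrak n\approx p^{2-2\beta}du$ on this shell. Write $\ell_\Lambda=\log(2\Lambda)$ and $\alpha'=\alpha\nu/2$.

**Lemma 5.1.** *For integrals over $\gamma\approx p$,*
$$
\int b^{-2}d\mathfrak n\lesssim p^{-2\beta}\Lambda^{-2}\ell_\Lambda,\qquad\int b^{-2}\varpi_b\,d\mathfrak n\lesssim p^{-2\beta}\Lambda^{-2}\ell_\Lambda\min\Big(p,\frac\Lambda{\langle x\rangle}\Big),\tag{5.2}
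$$
$$
\int(b/\Lambda)^{\alpha'}\mathfrak f\,d\mathfrak n\lesssim p^{2-2\beta-g}\Lambda^{-3}.\tag{5.3}
$$
*Suppose $\max(p^{-2},\Lambda^{-1})\lesssim d\le\sigma_0$, and restrict (5.3) to $|\hat w-e|\lesssim\sqrt d$. Then its right side gains a factor $\mathfrak d_{d,e}$. If $|x|\le|t|/4$, it gains a factor $d$.*

*Proof.* If $p\approx1$, then $\varpi_b\approx1$. Either $b\approx\Lambda$, or $|t|\approx\Lambda$ and we use $du=|t|^{-3}d\mathbf b$.

Let $p$ be large. Unless $|x|\approx|t|\approx\Lambda$, we have $b\approx\Lambda$. In that case we use $\varpi_b\lesssim p$, together with the fact that the angular mean of $\varpi_b$ is $O(\Lambda/\langle x\rangle)$.

If $|x|\approx|t|\approx\Lambda$, then $b^{-2}\varpi_b\lesssim\langle x\times\hat w\rangle^{-2}$, and angular integration gives (5.2). Since $x\times\hat w=-x\times\mathbf b/t$, we also have $\varpi_b\lesssim1/\sin\angle(x,\mathbf b)$. Integration in $\mathbf b$ gives (5.3), because $2-2\nu<2$.

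The restricted shell has measure $O(p^{-2\beta}d)$. This gives the gain $d$ when $|x|\le|t|/4$. If $\rho=|x\times e|\gg\sqrt d\,\Lambda$, then $b\gtrsim\rho$ and $\varpi_b\lesssim b/\rho$, so $\mathfrak f\lesssim p^{-g}\rho^{-3}$. Finally, $d\rho^{-3}\lesssim d^{-1/2}\Lambda^{-3}\mathfrak d_{d,e}\lesssim p\,\Lambda^{-3}\mathfrak d_{d,e}$. ∎

**Lemma 5.2.** *Let $a(w)$ be supported in $\gamma\approx p$. If $|a|_1\le1$ and $|h|_1\le\Lambda^{-3+\alpha_1}$ with $0\le\alpha_1\le2\alpha$, then*
$$
\Big|\int a\,\mathcal F[h]\,dw\Big|\lesssim p^{2-2\beta}\Lambda^{-3+\alpha_1}\ell_\Lambda.
$$
*If $|a|_2\le1$ and $|h|_2\le\Lambda^{-3}$, this integral has $\mathcal Y$ norm $O(p^{2-2\beta+2\alpha})$.*

*Proof.* The lags $s\le1$ in $\mathcal F[h]$ are estimated directly. For $s\ge1$ use
$$
(\nabla_xh)(t-s,x-su,w)=s^{-1}\big\{(\nabla_uh)(t-s,x-su,w)-\nabla_u[h(t-s,x-su,w)]\big\}.
$$
Since $\nabla_u=\gamma B^{-1}\nabla^*$, each integration by parts in $u$ trades an $x$-derivative for a factor $p^2/s$. The contribution of the lag $s$ is thus bounded by
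$$
p^2s^{-1}\int(|t-s|+b)^{-3+\alpha_1}d\mathfrak n.
$$
Under the second hypothesis, its $x$-gradient gains another factor $p^2/s$. Its increment by $\eta$ therefore gains $(p^2|\eta|/s)^\alpha$. Conclude with (5.2) and
$$
\int_1^\infty\frac{(|t-s|+b)^{-3+\alpha_1}}s\,ds\lesssim\Lambda^{\alpha_1}\big(\Lambda^{-3}\ell_\Lambda+\Lambda^{-1}b^{-2}\big),\qquad\int_1^\infty\frac{(|t-s|+b)^{-3}}{s^{1+\alpha}}ds\lesssim\Lambda^{-3}+\Lambda^{-1-\alpha}b^{-2}.\quad∎
$$

**Lemma 5.3.** *Let $\mathsf u$ be either $f^\flat(t,x-Z,w)\mathcal J$, or $a(w)f^\flat(t,x,w)$ with $|a|_1\le1$. For $|\eta|\le\Lambda/100$,*
$$
\Big|\int\big(\mathsf u(t,x+\eta,w)-\mathsf u(t,x,w)\big)dw\Big|\lesssim\bar\epsilon|\eta|^\alpha\sum\int\gamma^{2\alpha}(b/\Lambda)^{\alpha'}\mathfrak f\,d\mathfrak n.
$$
*The sum is over the base points $x$ and $x+\eta$. In the second case the integrals are over $\operatorname{supp}a$.*

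*Proof.* If $|t|\le\Lambda/10$, then $b\approx\Lambda$, and we compare the two integrands at the same $w$.

Otherwise we integrate in $u$ and compare $(x,u)$ with $(x+\eta,u+\eta/t)$. These points have the same $\mathbf b$. Their momenta are at $|\cdot|_*$-distance $O(\gamma^2|\eta|/\Lambda)$. Since $X\le\min(1,\gamma/\Lambda)$, the values of $Z$ and $\mathcal J$ differ by the same amount.

In both cases $\mathfrak r\lesssim|\eta|\gamma^2(b/\Lambda)^{\nu/2}$. Where this last quantity is small, apply the Hölder bound of Proposition 4.3. Where it is not small at one of the points, it is not small at the other either, if that point exists. There we bound each term separately by the pointwise estimate. ∎

### 5.3. Proof of Proposition 3.1

By (4.4), $|\mathcal J-q|_1\lesssim\epsilon\bar\gamma^{\beta-1+2\nu}\Lambda^{-3/2}$, and $|\mathcal J-q-\mathcal J_1|_1$ is bounded by the square of this quantity. Hence
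$$
|T_1|_1\lesssim\epsilon^2\Lambda^{-3}\sum_pp^{1-2\beta}p^{2\beta-2+4\nu}\lesssim\epsilon^2\Lambda^{-3}.
$$
Lemmas 4.2 and 5.2 give $\|T_2\|_{\mathcal Y}\lesssim\epsilon^2\sum_pp^{3/2-2\beta+2\alpha}\lesssim\epsilon^2$.

For $T_3$ we use (4.9) and (5.2), with $\bar p=\min(p,\Lambda^{1/2})$:
$$
|T_3|_\alpha\lesssim\epsilon^2\ell_\Lambda\sum_pp^{1-2\beta}\Big(p^{\beta-1+\varkappa}\Lambda^{-3-2c}+\bar p^{\,\beta+\varkappa+2\nu}\Lambda^{-7/2}\Big)\lesssim\epsilon^2\Lambda^{-3}.
$$
Here we used $\bar p^{\,\beta+\varkappa+2\nu}\le p\Lambda^{3/8}$.

Finally, Proposition 4.3, Lemma 5.3 and (5.3) give $\|T_4\|_{\mathcal Y}\lesssim\bar\epsilon$. Replacing the integrand of $T_4$ by $q\mathbf 1_{t\ge0}f_0(x-t\hat w,w)$ costs $O(\epsilon^2\Lambda^{-3+\alpha})$, again by Proposition 4.3 and (5.3). ∎

## 6. Decay of the oscillatory field

### 6.1. A convolution lemma

Let $\mathfrak s=\Lambda^{-3-c}\langle x\rangle^{-1}$. This weight is integrable on $\mathbb R^4$.

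**Lemma 6.1.** *For $\sigma\le1$ and $n\in\{\frac12,2\}$, we have $\mathcal E^n_{\sigma,e}*\mathfrak s\lesssim\mathcal E^n_{\sigma,e}$.*

*Proof.* Write $\mathcal E^n=\mathfrak a(\Lambda)\mathfrak d$ and $\mathfrak w(\ell)=\sigma^{-1/2}(1+\sigma\ell)$. Consider source points at distance $\approx R$ from the origin and $\approx\ell$ from $(t,x)$, where $R,\ell\ge1$ are dyadic. Put $m=\min(R,\ell)$. Integrate first along $e$, then in time, then transversally. The logarithms are absorbed by $R^{-c/2}$, so this region contributes at most
$$
\mathfrak a(\ell)\,R^{-3-c/2}\,m\min(m,\mathfrak w(\ell))^2.\tag{6.1}
$$

- If $R\gg\Lambda$, then $\ell\approx R$. Both $\mathfrak a(\ell)$ and $\mathfrak w(\ell)/\ell$ decrease, and $\min(1,\mathfrak w(\Lambda)/\Lambda)^2\lesssim\mathfrak d$.
- If $R\approx\Lambda$, use that $\mathfrak a(\ell)\,\ell\min(\ell,\mathfrak w(\ell))^2$ increases with $\ell$, since $n\le2$.
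- If $R\ll\Lambda$, then $\ell\approx\Lambda$. When $R\gtrsim|x\times e|$, use (6.1). Otherwise the kernel is comparable with $\mathcal E^n(t,x)$, and the source has mass $O(R^{-c})$.

In each case the bound is $R^{-c/2}\mathcal E^n(t,x)$. For each $R$ there are $O(\log2R)$ values of $\ell$, so the sum converges. ∎

### 6.2. Collective oscillations

Call a superposition $\int a_\iota(D)S_\iota\,d\iota$ *admissible* if each $a_\iota$ is a box or an outer symbol and $\int|S_\iota|\,d\iota\lesssim\bar\epsilon\,\mathfrak s$.

**Proposition 6.2.** *The difference $\tilde\psi(D)J'-\int\hat w\,\mathsf r_w(D)f^\flat\,dw$ is admissible.*

*Proof.* For fixed $w$, the functions $\chi^{osc}$, $\phi^{res}$, $f^{res}$ and their derivatives have spectrum in $\mathcal N$. Here we use that $\mathcal F$, a limit of convolutions, does not enlarge the spectrum. By (2.4), every multiplier supported in $\mathcal N$ annihilates a product of two such functions. We call these *wave products*.

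Any source may first be mollified by a cutoff equal to $1$ on $\mathcal N$. Thus $\delta_{t=0}\Pi_0$ gives an admissible term. We now treat (5.1), with $q$ a component of $\hat v$.

*The terms $T_1$ and $T_2$.* Since $Q_2$ is a wave product, $\tilde\psi(D)T_2=0$. Up to wave products, $T_1$ is cubic in $\chi$ or contains a factor $A$. By (4.4) and (B3), that part is $O(\epsilon^2\Lambda^{-9/2+2\alpha})$.

*The sum $T_3+T_4$.* In the convolution with the mollifier, change variables from $x$ to $y$ and expand the kernel to first order in $\tilde Z$. This replaces $T_3+T_4$ by
$$
\int qf^\flat dw-\operatorname{div}\int q\tilde fZ\,dw-\int\tilde f\,\nabla_x\chi\cdot\nabla q\,dw.\tag{6.2}
$$
The error is bounded by a rapidly decaying kernel convolved with $\epsilon^2\int X^2|\tilde f|dw$. By (4.9) and (5.2), the latter is
$$
\lesssim\epsilon^3\sum_pp^{\varkappa-1}\Lambda^{-3-4c}\langle x\rangle^{-1}\ell_\Lambda\lesssim\epsilon^3\mathfrak s.
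$$

In the last two integrals of (6.2), write $\tilde f=f^{res}+\mathcal F[h_0-\phi^{res}]+f^\flat$. By Lemma 5.2 and (5.3), the second and third summands contribute
$$
\lesssim\epsilon^2\sum_pp^{2-2\beta}p^{\beta-1}\Lambda^{-4-2c+2\alpha}\ell_\Lambda\lesssim\epsilon^2\mathfrak s.\tag{6.3}
$$
The first summand gives wave products and the term $f^{res}A\cdot\nabla q$. That term is covered by
$$
\epsilon\Lambda^{-3+2\alpha}\int\gamma^2|f^{res}|\,dw\lesssim\epsilon^2\Lambda^{-13/4+2\alpha}\langle x\rangle^{-1}\ell_\Lambda\lesssim\epsilon^2\mathfrak s,\tag{6.4}
$$
which follows from (4.9), (5.2) and $\bar\gamma^{1+\varkappa}\le\Lambda^{3/4}$.

*The first integral in (6.2).* By (4.2), it remains to show that $\int q\,\mathsf n_w(D)Lf^\flat dw$ is admissible. The Vlasov equation in the new variables gives
$$
Lf^\flat=\nabla(\tilde h-h_0)\cdot\nabla\mu+\operatorname{div}_w(\tilde f\,\nabla_y\tilde h)-\operatorname{div}_y(\tilde f\,\nabla_w\tilde h)+\delta_{t=0}\,f_0(x_0,v_0).
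$$
Integrate by parts in $w$, and put $\operatorname{div}_y$ on the symbol. By Section 4.2, $\mathsf n_w$ and $\nabla^*(q\mathsf n_w)$ are combinations of boxes and outer symbols whose coefficients sum to $O(\gamma^2)$. For $Bk\,\mathsf n_w$ the sum is $O(\gamma)$.

The initial term is admissible after mollification. In the first term, discard the wave product $Z\cdot\nabla\phi^{res}$. By (4.6), the rest is bounded as in (6.3).

In the divergence terms, discard the wave products of $f^{res}$ with derivatives of $\phi^{res}$. By (4.3) and (4.5), the rest is bounded by (6.4) plus
$$
\epsilon\Lambda^{-9/4}\int\gamma^2|\tilde f-f^{res}|\,dw\lesssim\epsilon^2\Lambda^{-17/4}\ell_\Lambda\lesssim\epsilon^2\mathfrak s.
$$
All sums over $p$ converge. This also justifies the integration by parts, with dyadic cutoffs in $\gamma$. ∎

### 6.3. Resonant interaction

For $d\le\sigma_0$, take a smooth partition of unity $\{\pi_{e'}\}$ in $w/|w|$, subordinate to caps of radius $\sqrt d$ with $\sqrt d$-separated centres $e'$. Let $a$ be an outer symbol or a box of scale $\gtrsim d$. Define
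$$
U_{d,e'}=\int\pi_{e'}(w)\Big(a\psi G\,\frac{k\cdot\hat w}\tau\,\mathsf r_{d,w}\Big)(D)f^\flat\,dw.
$$

**Lemma 6.3.** *If $d^\beta\Lambda\le1$, then $|U_{d,e'}|\lesssim\bar\epsilon\,d^{g/4}d^{2+\beta}$. If $d^\beta\Lambda\ge1$, then*
$$
|U_{d,e'}|\lesssim\bar\epsilon\,d^{g/4}d^{1-2\beta}\Lambda^{-3}\mathfrak d_{d,e'}.
$$
*In the second bound, $\mathfrak d_{d,e'}$ may be replaced by $d$ when $|x|\le|t|/8$.*

*Proof.* The symbol and its $\nabla^*$-derivative are $G$ times resonant boxes. Their kernels are bounded by the right side $\mathfrak K$ of (2.6), with scale $d$, axis $e'$ and $n=N$. Only momenta $\gamma\gtrsim d^{-1/2}$ occur.

Use (2.10), with small fixed $\eta_j$, to replace $f^\flat$ by its spatial increments. Then split the convolution according to the dyadic distance $\ell\ge1$ between the source point and $(t,x)$.

For fixed $w$ we have $\int_{|\mathbf b|\le R}\mathfrak f\,d\mathbf b\lesssim\gamma^{-g}\log(2+R)$. The relevant momenta have $\gamma^{-g}d\mathfrak n$-measure $O(d^{1+\beta+g/2})$. So the distance $\ell$ contributes
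$$
\lesssim\bar\epsilon\log(2/d)\,\frac{d^2\ell\,\log(2+\Lambda+\ell)}{(1+d\ell)(1+d^\beta\ell)^N}\,d^{1+\beta+g/2}.
$$
Summation proves the first claim. If $d^\beta\Lambda\ge1$, the sum over $\ell\ge\Lambda/100$ is
$$
\lesssim\bar\epsilon\,d^{2+\beta+g/4}(d^\beta\Lambda)^{-3}=\bar\epsilon\,d^{g/4}d^{1-2\beta}\Lambda^{-3}\,d.
$$
This suffices, since $d\lesssim\mathfrak d_{d,e'}$.

For source points $(t',x')$ at distance at most $\Lambda/100$, apply Lemma 5.3, using the kernel as the weight in $w$. Then apply the restricted form of (5.3), and sum over $p\gtrsim d^{-1/2}$. The $w$-integral is bounded by
$$
\bar\epsilon\,\mathfrak K(t-t',x-x')\,d^{\beta-1+g/2-\alpha}\Lambda^{-3}\mathfrak d_{d,e'}(t',x').
$$
The last factor may be replaced by $d$ if $|x|\le|t|/8$. Finally,
$$
\mathfrak d_{d,e'}(t',x')\lesssim\frac{\mathfrak d_{d,e'}(t,x)}{\mathfrak d_{d,e'}(t-t',x-x')},\qquad\|\mathfrak K/\mathfrak d_{d,e'}\|_{L^1}\lesssim d^{2-3\beta}\log(2/d).
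$$
Since $\alpha<g/4$, the lemma follows. ∎

### 6.4. Proof of Proposition 3.2

By (2.2), we must estimate the multiplier $a\psi Gk/\tau$ applied to $\tilde\psi(D)J'$. For (B2), $a$ is a $(\sigma,e)$-box. For (B1), $a=ik$, and we set $\sigma=1$. Let $n=2$ if $a$ is resonant, and $n=1/2$ otherwise. We insert Proposition 6.2.

*Admissible terms.* The product of two boxes is a box at the smaller scale. A nonzero product with a resonant box is resonant at the scale of that box. By Proposition 2.2 and (2.5), every kernel that occurs is $O(\mathcal E^n_{\sigma,e})$. Lemma 6.1 then gives the bound $\bar\epsilon\,\mathcal E^n_{\sigma,e}$.

*Resonant terms.* These are the $U_{d,e'}$ with $d\lesssim\sigma$ and $|e'-e|\lesssim\sqrt\sigma$. For each $d$ there are $O(\sigma/d)$ caps.

If $d^\beta\Lambda\le1$ or $|x|\le|t|/8$, we count the caps and use $\sigma\lesssim\mathfrak d_{\sigma,e}$. Otherwise $|x|\approx\Lambda$ and $\mathfrak d_{d,e'}\approx d/(d+\sin^2\angle(x,e'))$, so $\sum_{e'}\mathfrak d_{d,e'}\lesssim\log(2/d)\,\mathfrak d_{\sigma,e}$. In all cases Lemma 6.3 gives
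$$
\sum_{e'}|U_{d,e'}|\lesssim\bar\epsilon\,d^{g/8}\,\frac{d^2\,\mathfrak d_{\sigma,e}}{(1+d\Lambda)(1+d^\beta\Lambda)^2}.
$$
If $a$ is resonant, only $d\approx\sigma$ occurs. Otherwise we use that $d^2(1+d\Lambda)^{-1}(1+d^\beta\Lambda)^{-1/2}$ increases with $d$. Either way, the sum over $d$ is $O(\bar\epsilon\,\mathcal E^n_{\sigma,e})$.

*Exchange of integrals.* It remains to justify applying the Green function term by term. For fixed $a$, its kernel is $O(\Lambda^{-3/2})$, so its convolution with $\tilde\psi(D)J'$ converges absolutely. This convolution agrees with (2.2), as one sees by truncating $J$ and using (2.3).

A $(d,e')$-box is adapted to a plate of size $d\times\sqrt d\times\sqrt d\times1$, so the kernels of boxes are uniformly integrable. The admissible superposition therefore converges in $L^1(\mathbb R^4)$.

For the resonant terms, the convolution of the absolute values of the two kernels is $O((1+d\Lambda)^{-3/2})$. The corresponding source has mass $O(d^\beta R\log R)$ in a spacetime ball of radius $R\ge2$. At each point the iterated integrals are thus dominated by $\sum_dd^{\beta-1}\log(2/d)<\infty$, and Fubini's theorem applies.

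This proves Proposition 3.2 and completes the proof of Theorem 1.1. ∎
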